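\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}

\title{Backward Uniqueness for Mean Convex Flows\\ through Neck Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a mean convex mean curvature flow in $\R^3$, or a two-convex flow in any dimension, is determined by the region it bounds at a later time, provided no component has become extinct. The flow may pass through arbitrary neck singularities, including degenerate necks of Type II.
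\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^{n+1}$, $n\ge2$, be a bounded open set with smooth mean convex boundary. The weak mean curvature flow of $\partial\Omega$ meets each $X\in\Omega$ at exactly one time $u(X)$. This \emph{arrival time} vanishes on $\partial\Omega$ and solves
\begin{equation}\label{lse}
|Du|\dv\Big(\frac{Du}{|Du|}\Big)=-1.
\end{equation}
Its critical points are the singularities of the flow. Each has a tangent flow $S^{n-k}\times\R^k$ \cite{Wh03,HK17}. The singularity is \emph{spherical} if $k=0$ and a \emph{neck} if $k=1$. There are no others when $n=2$ or when $\partial\Omega$ is two-convex.

Does the region left at time $T$ determine the flow before $T$? It does if the flow is smooth up to and including time $T$ \cite{Hu19}. At a singular time there is no such general principle. A solution of the heat equation can be driven to zero in finite time by a control acting on a small set, and a singularity might act as such a control. Our main result is that a neck never does.

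\begin{theorem}\label{main}
Let $u$ and $v$ be the arrival times of two bounded smooth mean convex domains, and let $T>0$. Suppose that every singularity of either flow at time $T$ is spherical or a neck. If $\{u>T\}=\{v>T\}$, then $u=v$ in a neighborhood of the closure of this set.
\end{theorem}

\begin{corollary}\label{cor}
Let the two domains lie in $\R^3$, or have two-convex boundaries. Suppose that no component of either flow becomes extinct by time $T$, in the sense that neither $u$ nor $v$ has a local maximum with value in $(0,T]$. If $\{u\ge T\}=\{v\ge T\}$, then the domains are equal.
\end{corollary}

\emph{Remarks.}

1. Daniels-Holgate and Hershkovits \cite{DH25}, building on work of Wang \cite{Wa14}, proved backward uniqueness through isolated asymptotically conical singularities. With Sz\'ekelyhidi \cite{DHS26} they proved it for the conjugate linearized equation at nondegenerate cylindrical singularities. For (\ref{lse}), Strehlke \cite{St18} showed that infinite order agreement with the solution for a ball at its maximum forces equality. Local backward uniqueness fails \cite{HZ25}.

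2. The main difficulty here comes from degenerate necks of odd order $m$ (see \cite{AV97}). On one side of such a neck a thin finger retracts into the singular point. Its tip is modeled on the bowl soliton and has curvature of order $(T-t)^{-1+1/m}$, far above the Type I rate. We know of no earlier backward uniqueness theorem through such a singularity. We rely on the recent \L ojasiewicz inequality of Fang, Han and Wang \cite{FHW26}.

3. Some hypothesis on extinction is needed in Corollary \ref{cor}, since a small disjoint ball leaves no trace. We do not treat cylinders with $k\ge2$, or recovery of the flow from a proper part of a time slice.

\section{Proof of Theorem \ref{main}}

Subtract $T$ from $u$ and $v$, and put $d=n-1$. We write $D$ for Euclidean derivatives. On the level sets of $u$ we write $\nu,g,A,H,\nabla,\Delta$ for the outer normal and the usual geometric quantities, and $\partial_t$ for the derivative along normal trajectories. Thus $Du=-\nu/H$, $\partial_tg=-2HA$, and $A=-HD^2u$ on tangent vectors. We use the following known results.

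\textbf{(A)} \cite{CM16,HK17} The function $u$ is twice differentiable. Near the level $0$ its Hessian is bounded, and $|D^ju|\le C_j|Du|^{2-j}$ at regular points for $j\ge2$. At a critical point $D^2u$ is a negative multiple of a nonzero orthogonal projection. Spherical points are strict local maxima. At a neck on the level $0$ there are coordinates $X=(x,z)\in\R^n\times\R$ in which
\[
u=P+o(|X|^2),\qquad Du=DP+o(|X|),\qquad P=-|x|^2/(2d).
\]

\textbf{(B)} \cite{HK17,CHH22,CHHW22} At such a neck, let $X_j\to0$, $\lambda_j\to0$ and $|Du(X_j)|\le C\lambda_j$. A subsequence of
\[
u_j=\lambda_j^{-2}\big(u(X_j+\lambda_j\,\cdot)-u(X_j)\big)
\]
converges in $C^1_{\rm loc}$, and smoothly away from critical points of the limit, to the arrival time $U$ of a convex ancient flow. We call $U$ a \emph{blow-up} at $(X_j,\lambda_j)$. Its flow is compact, a shrinking cylinder $S^d\times\R$, or a translating bowl. In the last two cases, up to a rigid motion and a constant, $U=P$ or $U=bz-b^2F(x/b)$, where $b>0$ and $F$ is uniformly convex.

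\textbf{(C)} \cite[Theorem 1.4]{SWX25} and \cite[Theorem 1.1]{FHW26}. Put $\tau=-t$, $s=\log(1/\tau)$ and $y=z/\sqrt\tau$. On compact sets, the height of $\tau^{-1/2}\{u=t\}$ over the tangent cylinder is either $\sqrt{2d}\,(y^2-2)/(4s)+o(1/s)$ or exponentially small in $s$. Interior estimates give the same for its derivatives. The neck is called \emph{nondegenerate} in the first case and \emph{degenerate} in the second. Let $h(z)=\max_{|x|\le r_0}u(x,z)$ for a small fixed $r_0$. Near the origin one of the following holds.
\begin{itemize}
\item[(i)] $|u|^{1/2}\le C|Du|$.
\item[(ii)] The neck is nondegenerate, and $|X|/\log(1/|X|)+(|u|/\log(1/|u|))^{1/2}\le C|Du|$.
\item[(iii)] The neck is degenerate, $h=c_0z^m+o(|z|^m)$ for some integer $m\ge3$ and $c_0\ne0$, and $|X|^{m-1}+|u|^{1-1/m}\le C|Du|$.
\end{itemize}

\textbf{(D)} \cite{Fr58} A graphical mean curvature flow $f$ with bounded $C^3$ norm satisfies interior estimates $|D^i\partial_t^jf|\le C^{1+i+j}(i+2j)!$.

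Let $\mathcal K$ be the closure of $\{u>0\}=\{v>0\}$. The comparison principle (Lemma \ref{comp} with $b=0$) gives $u=v$ on $\mathcal K$, and hence $Du=Dv$ there. So $u$ and $v$ have the same set $\mathcal S$ of critical points in $\mathcal K\cap\{u=0\}$. These points are not spherical, so they are necks. The axis is the same for both flows, because $\mathcal K$ lies in a cusp about it.

At a point of $\mathcal S$, taken as the origin, there are $p_j\to0$ with
\begin{equation}\label{ekeland}
u(p_j)>0,\qquad |Du(p_j)|^2=o(u(p_j)).
\end{equation}
Indeed, given $\eta>0$, choose $r$ so small that $\sqrt{u_+}\le\eta|X|/4$ on $B_r$, and choose $X_0\in B_{r/2}$ with $u(X_0)>0$. The function $\sqrt{u_+}-\eta|X-X_0|$ has a positive interior maximum on $B_r$, where $|D\sqrt u|\le\eta$.

This excludes (i) for both $u$ and $v$. Thus $\mathcal S$ is finite, and there are $N\ge3$ and $\theta\in(3/4,1)$ such that
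\begin{equation}\label{loj}
|Du|\ge c\,(|X|^N+|u|^\theta)
\end{equation}
near each of its points, and likewise for $v$. We take $\theta\ge1-1/m$ for all the orders $m$ that occur, and fix
\[
\delta=1/(4N),\qquad \beta=1+\delta/2 .
\]

A point of $\{u=0\}\setminus\mathcal K$ is a local maximum, so such points cannot accumulate on $\mathcal K$. Hence, for small $\tau=-t>0$, the parts $M_t$ of $\{u=t\}$ in a small neighborhood of $\mathcal K$ form a smooth closed flow. Near a point of $\mathcal S$ we have $|X|\le C(|z|+\sqrt\tau)$ on $M_t$.

We say that a neck \emph{has a finger} if (iii) holds with $m$ odd. We then orient the axis so that $c_0>0$, and call the side $z<0$ the finger. On it $-\tau\le h(z)<0$, so
\begin{equation}\label{short}
|z|\le C\tau^{1-\theta}.
\end{equation}
At every other point of $\mathcal S$ we have $h>0$ on both sides. In case (iii) this is because $0\in\mathcal K$, and in case (ii) it follows from Lemma \ref{uz}.

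The proof has three steps. The first shows that the flows agree to infinite order, which makes the equation for their difference essentially linear.

\begin{proposition}\label{flat}
For small $\tau$ there is a function $\phi$ on $M_t$ with $v(X+\phi\nu)=t$. It is $O(\tau^K)$ for every $K$, as are its derivatives, and
\begin{equation}\label{lin}
|\partial_t\phi-\Delta\phi-|A|^2\phi|\le\tau(|\phi|+|\nabla\phi|).
\end{equation}
Moreover, $|\phi|\le Ce^{-c/\sqrt\tau}$ at distance at least $\tau^\delta$ from $\mathcal S$, and $|\phi|+|\nabla\phi|\le Ce^{-c/\tau}$ outside any fixed neighborhood of $\mathcal S$.
\end{proposition}

The second step carries smallness from the regular part into the necks.

\begin{proposition}\label{decay}
Let $\gamma<1$. Each point of $\mathcal S$ has a neighborhood in which, for small $\tau$,
\[
|\phi|\le\exp\big(-\tau^{-\gamma}(|z|+\sqrt\tau)\big),
\]
except possibly at points of a finger with $z\le-7\sqrt\tau$.
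\end{proposition}

The last step is a Carleman estimate on all of $M_t$, including the fingers.

\begin{proposition}\label{zero}
The function $\phi$ vanishes for all sufficiently small $\tau$.
\end{proposition}

Proposition \ref{zero} says that $v=u$ on $M_t$ for small $\tau$. This proves Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
We return to the original time variable. By (A) there are no interior local minima, so $\{u>T\}=\{v>T\}$. If $\{u>t\}=\{v>t\}$ for one $t>0$, the comparison principle gives the same for all larger $t$. Hence equality holds at the infimum $t_*$ of such $t$. Suppose $t_*>0$. As $t_*$ is not a local maximum value, the closure of this set equals both $\{u\ge t_*\}$ and $\{v\ge t_*\}$. Theorem \ref{main} then gives equality for some $t<t_*$, a contradiction. So $t_*=0$.
\end{proof}

\section{The arrival time near a neck}

In this section the origin is a point of $\mathcal S$. It is an isolated critical point and not a local maximum, so no blow-up is compact. Our aim is an axial coordinate that is almost convex on $M_t$.\footnote{The blow-up arguments follow the method of Simon \cite{Si97}. Improving the axis from scale to scale is also the idea of neck improvement in \cite{BC19} and of the regularity theory in \cite{SWX25}.}

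We begin with a local comparison principle. In it, $u$ and $v$ may be any rescaled and translated arrival times, with constants added.

\begin{lemma}\label{comp}
Let $G$ be a bounded open set, $b\in C^2(\overline G)$ and $|D^2v|\le\Lambda$. Let $\eps>4n\Lambda\sup|Db|+2n\sup|Db|$ and $\mu>n\sup|D^2b|$, and suppose $u$ is defined on the closed $\eps$-neighborhood $G_\eps$ of $G$. Then
\[
\sup_G(v-u-b)\le\sup_{\partial G}(v-u-b)+\eps\sup_{G_\eps}|Du|+\mu\osc_{G_\eps}u .
\]
\end{lemma}

\begin{proof}
Maximize $v(X)-b(X)-(1+\mu)u(Y)$ over $X\in\overline G$ and $|Y-X|\le\eps$. If the maximum has $X\in\partial G$, the estimate follows. Suppose instead that $X\in G$.

The point $Y$ minimizes $u$ on $\overline B_\eps(X)$, so it is not critical, by the form of the Hessian in (A). Thus $Y=X+\eps\nu$, and the principal curvatures $\lambda_i$ at $Y$ are at most $1/\eps$. Translating both points gives $D(v-b)(X)=(1+\mu)Du(Y)$. Since $1/H\ge\eps/n>2|Db|$, the point $X$ is regular for $v$, and its normal $\nu'$ satisfies $|\nu'-\nu|\le2H|Db|$.

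Let $e_i$ be a principal direction and $\alpha_i=\max(\lambda_i,0)$. Vary the points by
\[
X_r=X+re_i,\qquad Y_r=X_r+\eps(\nu\cos\alpha_ir+e_i\sin\alpha_ir).
\]
The second derivative of $u(Y_r)$ at $r=0$ is
\[
H^{-1}\big(\eps\alpha_i^2-(1+\eps\alpha_i)^2\lambda_i\big)\le-H^{-1}(\lambda_i+\eps\alpha_i^2).
\]
Summing gives $\sum_iD^2(v-b)(e_i,e_i)\le-(1+\mu)(1+\eps H/n)$. On the other hand, (\ref{lse}) gives $\sum_iD^2v(e_i,e_i)\ge-1-2\Lambda|\nu'-\nu|$. Hence $\mu+\eps H/n\le4\Lambda H|Db|+n|D^2b|$, contrary to the choice of $\eps$ and $\mu$.
\end{proof}

\begin{lemma}\label{liou}
Let $u_j$ and $v_j$ be rescalings as in (B) that converge to the same cylinder. Let $w_j$ be either $(v_j-u_j)/\delta_j$ or $(\partial_{e_j}u_j-c_j)/\delta_j$, where $\delta_j>0$ and $|e_j|=1$. Suppose that $\limsup_j\sup_{B_R}|w_j|\le CR^K$ for every $R\ge1$.

Then a subsequence converges locally uniformly on $\R^{n+1}$. The limit $W$ is a finite sum of continuous functions, homogeneous about a point of the axis, with degrees in $d^{-1}\mathbb Z\cap[0,K]$. If $K<2$, then $W$ is affine.
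\end{lemma}

\begin{proof}
We may assume that the limit cylinder is $P$, and in the first case that $\delta_j\to0$. Away from the axis, both the difference of the two radial graphs and $\partial_{e_j}u_j-c_j$ solve linear uniformly parabolic equations. Interior estimates give a limit $W$ there, which solves the heat equation on the shrinking cylinder $|x|^2=-2dt$.

The coefficient of a spherical harmonic of degree $l$ in $W$ has the form $|x|^{l(l+d-1)/d}f(z,t)$, where $f_t=f_{zz}$ for $t<0$. By the growth bound and the Liouville theorem for the heat equation, $f$ is a polynomial of parabolic degree at most $K-l(l+d-1)/d$. This gives the stated form of $W$. The only terms of degree less than $2$ are $1$, $z$ and the $x_i$.

It remains to prove convergence at a point $(0,z_0)$. Given $\eta>0$, put
\[
b=W(0,z_0)+\eta+M(z-z_0)^2,\qquad G=\{|x|<r,\ |z-z_0|<1\}.
\]
We can fix $M$ so that, for every small $r$, we have $w_j\le b$ on $\partial G$ for large $j$. In the first case apply Lemma \ref{comp} with $\delta_jb$. In the second apply it to $u_j(\cdot+\lambda e_j)-\lambda c_j$ and $u_j$ with $\lambda\delta_jb$, and let $\lambda\to0$. Either way $\limsup_j\sup_G(w_j-b)\le CMr$. Let $r\to0$ and then $\eta\to0$, and argue in the same way for $-w_j$.
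\end{proof}

Fix $0<\eps<(1-\theta)/2$ and put $\alpha=1-\eps$.

\begin{lemma}\label{uz}
At a nondegenerate neck, $u_z=(z+o(|X|))/(2\log(1/|X|))$. At a degenerate neck, $|u_z|\le C|X|^{1+\alpha}$.
\end{lemma}

\begin{proof}
Let $f(\lambda)=\lambda/\log(1/\lambda)$ in the first case. In the second let $f(\lambda)=\lambda^{1+\mu}$, with $\mu\in(0,\alpha)$ small. By (C), the functions $u_z(\lambda X)/f(\lambda)$ converge locally uniformly off the axis, to $z/2$ and to $0$ respectively.

Put $m(\lambda)=\sup_{B_\lambda}|u_z|$. Suppose $m/f$ is unbounded. Choose $\lambda_j\to0$ at which $m/f$ tends to infinity and is at least as large as at all larger radii. Lemma \ref{liou} applies to $u_z(\lambda_j\cdot)/m(\lambda_j)$. Its limit vanishes off the axis and has supremum $1$ on $B_1$, which is impossible. So $m\le Cf$. In the nondegenerate case Lemma \ref{liou} now extends the convergence to the axis.

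In the degenerate case, maximize $m(\lambda)/(\lambda^{1+\alpha}+\eta\lambda^{1+\mu/2})$ over $\lambda$. If the maxima were unbounded as $\eta\to0$, rescaling at the maximizing radii would give a nonzero affine $W$ with $|W|\le\max(|X|^{1+\alpha},|X|^{1+\mu/2})$. There is no such function, so $m\le C\lambda^{1+\alpha}$.
\end{proof}

Suppose for the moment that the neck is degenerate. Define
\[
E(X,\rho)=\min_{|e|=1}\ \sup_{B_\rho(X)}|\partial_eu|,
\]
and let $e(X,\rho)$ be a minimizer with nonnegative $z$-component. Fix a small $\rho_0$. For large $K$ and small $X\ne0$, let $\rho(X)$ be the least $\rho\ge2n|Du(X)|$ such that $E(X,\rho')\le K\rho'^{\,1+\alpha}$ for all $\rho'\in[\rho,\rho_0]$. Lemma \ref{uz} gives $\rho(X)\le C|X|$.

No blow-up is constant in two independent directions on the unit ball. By compactness, for small $X$ and $2n|Du(X)|\le\rho\le\rho_0$, any unit vectors $e,e'$ therefore satisfy
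\begin{equation}\label{nd}
\sup_{B_\rho(X)}(|\partial_eu|+|\partial_{e'}u|)\ge c\rho\min|e\pm e'| .
\end{equation}
Summing over dyadic scales, we get for $\rho(X)\le\rho\le\rho'\le\rho_0$
\begin{equation}\label{tilt}
\begin{gathered}
|e(X,\rho)-e(X,\rho')|\le CK\rho'^{\,\alpha},\qquad |e(X,\rho)-e_z|\le CK(|X|+\rho)^\alpha,\\
\sup_{B_{\rho'}(X)}|\partial_{e(X,\rho)}u|\le CK\rho'^{\,1+\alpha}.
\end{gathered}
\end{equation}

\begin{lemma}\label{stop}
One can fix $K$ so that the following holds for all small $X\neq0$. If $\rho=\rho(X)>2n|Du(X)|$ and $e=e(X,\rho)$, then
\[
\tfrac12K\rho^{1+\alpha}\le|\partial_eu|\le K\rho^{1+\alpha}\quad\text{on }B_\rho(X).
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $K_j\to\infty$ and $K_j|X_j|^\alpha\to0$. By continuity $E(X_j,\rho_j)=K_j\rho_j^{1+\alpha}$. Rescale at $(X_j,\rho_j)$ and put $\delta_j=K_j\rho_j^\alpha\to0$. By (\ref{tilt}) the blow-up is independent of $z$. It is thus a cylinder with axis $x=x_0$, and $|x_0|\le d/(2n)<1$. By Lemma \ref{liou},
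\[
w_j=\delta_j^{-1}\partial_{e_j}u_j\to W=a_0+a_1z+a_2\cdot(x-x_0),\qquad\sup_{B_1}|W|=1 .
\]

Suppose $a_1\ne0$. The map $(D_xu_j,w_j)$ converges to an invertible affine map, so by degree theory it has a zero at bounded distance. This zero is a critical point of $u$, hence the origin. So $|X_j|\le C\rho_j$, and Lemma \ref{uz} gives $E(X_j,\rho_j)\le C\rho_j^{1+\alpha}$. This contradicts $K_j\to\infty$.

Thus $a_1=0$. Replacing $e_j$ by the unit vector in the direction $e_j+\delta_jd\,a_2$ changes the limit to $a_0$. Minimality gives $|a_0|\ge1$. The affine function $|W|$ then attains its supremum at an interior point of $B_1$, so $W=\pm1$. The conclusion therefore holds for large $j$, a contradiction.
\end{proof}

\begin{lemma}\label{axis}
At either kind of neck, the axis of every blow-up is parallel to the $z$-axis.
\end{lemma}

\begin{proof}
By (B), it suffices to show that $U_z$ is bounded.

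Let the neck be nondegenerate. If $|X_j|\le C\lambda_j$, then $U$ is a translate of $P$. Otherwise $Du(X_j)=o(|X_j|)$, so $x_j=o(|z_j|)$. Lemma \ref{uz} then gives $u_z=(1+o(1))u_z(X_j)=O(\lambda_j)$ on each $B_{R\lambda_j}(X_j)$.

Let the neck be degenerate. If $X_j=0$ or $\rho(X_j)\le C\lambda_j$, then $U_z=0$ by (A) or (\ref{tilt}). Otherwise Lemma \ref{stop} gives $|\partial_{e_j}u|\le2|Du(X_j)|\le C\lambda_j$ on each $B_{R\lambda_j}(X_j)$, and $e_j\to e_z$.
\end{proof}

Applying this with $\lambda_j=|Du(X_j)|$ shows that $D_x^2u\le-c$ in a punctured neighborhood of the origin. So $u(\cdot,z)$ has a unique maximum point $q(z)\in\R^n\times\{z\}$, and $q$ is Lipschitz. We have $Du(q(z))=h'(z)e_z$, which is nonzero for $z\ne0$. With $\ell=|X-q(z)|$,
\begin{equation}\label{ell}
|D_xu|\asymp\ell,\qquad h(z)-u(X)\asymp\ell^2 .
\end{equation}

Call a point of $M_t$ \emph{slow} if $2HA\le\frac{1+\beta}{2\tau}\,g$ there, and \emph{fast} otherwise. At slow points $H^2\le n/\tau$, and at fast points $H^2\ge c/\tau$.

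\begin{lemma}\label{slow}
If $X_j\in M_{t_j}$ tend to the origin and $\tau_jH^2(X_j)$ is bounded, then the blow-up at $(X_j,1/H(X_j))$ is a cylinder. For small $\tau$, every fast point lies on a finger and has $h(z)\le-c\tau$.
\end{lemma}

\begin{proof}
Put $\lambda_j=1/H(X_j)$, and suppose the blow-up is a bowl. Then $|X_j|/\lambda_j\to\infty$ by (A), and so $|z_j|/\lambda_j\to\infty$. The functions $\lambda_j^{-2}(h(z_j+\lambda_jz)+\tau_j)$ converge to a nonconstant affine function. Since $\tau_j\le C\lambda_j^2$, the function $h$ changes sign within distance $C\lambda_j$ of $z_j$. But $h$ has constant sign on each side of $0$.

Now let $X_j$ be fast, with $\tau_j\to0$. We may assume $X_j\to0\in\mathcal S$. If $h(z_j)\ge-o(\tau_j)$, then (\ref{ell}) bounds $\tau_jH^2$, so the blow-up is a cylinder. On a cylinder the largest eigenvalue of $2HA$ is $1/(h-u)$. Hence $2\tau_jHA\le(1+o(1))g$ at $X_j$, a contradiction.
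\end{proof}

For a function $\zeta(X,t)$, put $\sigma=-\langle D\zeta,\nu\rangle$ and $\omega=\sigma/H=\langle D\zeta,Du\rangle$. Writing $\zeta_t$ for the derivative at fixed $X$, we have on $M_t$
\begin{equation}\label{ident}
\nabla\zeta=D\zeta+\sigma\nu,\qquad\nabla^2\zeta=D^2\zeta+\sigma A,\qquad\partial_t\zeta=\zeta_t+H\sigma .
\end{equation}

\begin{proposition}\label{zeta}
Let $a>0$. There is a smooth function $\zeta(X,t)$ with the following properties on $M_t$, for $X$ near the origin and small $\tau$.
\begin{itemize}
\item[\rm(Z1)] As $(X,t)\to(0,0)$, we have $D\zeta\to e_z$ and $\zeta-z=o(|z|+\sqrt\tau)$. Its Euclidean derivatives of order $i$ in $X$ and $j$ in $t$ are $O(\tau^{1-\eps-i/2-j})$ for $2\le i+2j\le4$.
\item[\rm(Z2)] At slow points $|\nabla\zeta|\ge1/2$. Uniformly at these points as $\tau\to0$, and for $2\le i+2j\le4$,
\[
\nabla^i\partial_t^j\zeta=o(\tau^{(1-i-2j)/2}),\qquad H\sigma=o(\tau^{-1/2}),\qquad HA(\nabla\zeta,\cdot)=o(\tau^{-1}).
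\]
\item[\rm(Z3)] Where $\zeta\ge\sqrt\tau$, we have $\nabla^2\zeta+a\zeta^{-1}d\zeta\otimes d\zeta\ge-C\tau^{-2\eps}g$.
\item[\rm(Z4)] If the neck has a finger, then everywhere
\begin{equation}\label{convex}
\sigma A\ge(cH|\sigma|^3-C\tau^{-2\eps})\,g .
\end{equation}
At fast points $\omega\ge c\tau^\theta$ and, with $\eps_1=\tau^{-\eps}\sqrt\omega$,
\begin{equation}\label{fine}
|D^2u\,D\zeta|+|\nabla\omega|+H^{-1}(|\nabla^2\omega|+|\partial_t\omega|)\le C\eps_1 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Property (Z2) follows from (Z1). Rescale by $\sqrt\tau$ about a sequence of slow points. If $\tau H^2\to0$, the flow converges to a static plane and $\zeta$, less a constant, converges to a linear function. Otherwise Lemmas \ref{axis} and \ref{slow} give a cylinder, on which $\zeta$, less a constant, converges to $z$. The same two lemmas give $|\nabla\zeta|\ge1/2$ near the origin.

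\emph{Nondegenerate necks.} Take $\zeta=z$. Where $z\ge\sqrt\tau$, Lemma \ref{uz} and (\ref{ell}) give
\[
0<u_z\le Cz/\log(1/z),\qquad H^{-2}\ge c\,h(z)\ge cz^2/\log(1/z).
\]
So $0<H\sigma\le C/z$. These points are slow, so by Lemma \ref{slow} we have $A/H\ge-\eta\,dz\otimes dz$ near the origin, for any fixed $\eta>0$. This proves (Z3).

\emph{Degenerate necks: construction.} For $z\ne0$, write $\rho=\rho(z)=\rho(q(z))$ and $e=e(z)=e(q(z),\rho)$. Put $\rho(0)=0$ and $e(0)=e_z$. Since $|h'|/2\le|\partial_eu(q)|\le K\rho^{1+\alpha}$, we have $\rho>2n|h'|$ for small $z\neq0$. So Lemma \ref{stop} applies. It gives $|h'|\asymp\rho^{1+\alpha}$, and $\partial_eu$ has the sign of $h'$ on $B_\rho(q)$.

Comparing $e(z)$ and $e(z')$ at a common scale, by (\ref{nd}) and (\ref{tilt}), gives
\[
|e(z)-e(z')|\le C\big(|z-z'|^\alpha+\rho(z)^\alpha+\rho(z')^\alpha\big).
\]
Define $\tilde e(z)=\inf_{z'}\big(e(z')+C\rho(z')^\alpha+C|z-z'|^\alpha\big)$ componentwise. Then $\tilde e\in C^\alpha$ and $|\tilde e-e|\le C\rho^\alpha$. The pair $(\int_0^z\tilde e\cdot dq,\ \tilde e)$ is a $C^{1,\alpha}$ Whitney jet on the Lipschitz graph $q$. Extend it to a $C^{1,\alpha}$ function on $\R^{n+1}$, and let $\zeta(\cdot,t)$ be the mollification of this function at scale $\sqrt\tau$. Then (Z1) holds.

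Let $X\in M_t$. By (\ref{loj}), $|h|\le C|h'|^{1/\theta}\le C\rho^2$, since $1+\alpha>2\theta$. So (\ref{ell}) gives $\sqrt\tau\le C(\ell+\rho)$, and therefore
\begin{equation}\label{close}
|D\zeta-e|\le C(\ell+\rho)^\alpha .
\end{equation}
We now prove (\ref{convex}) wherever $h'(z)\ge0$. This covers $z\ge0$, and all $z$ if there is a finger. By (\ref{ident}) it also gives (Z3). Let $c_1>0$ be a small constant.

\emph{The case $\ell\ge c_1\rho$.} By (\ref{tilt}) and (\ref{close}), $|\omega|\le C\ell^{1+\alpha}$. Also $H\le C/\ell$ and $\ell\ge c\sqrt\tau$. So $H|\sigma|=H^2|\omega|\le C\tau^{-\eps}$, which implies (\ref{convex}).

\emph{The case $\ell\le c_1\rho$.} Here $|Du|\le(Cc_1+o(1))\rho$. For small $c_1$, Lemma \ref{stop} and (\ref{close}) give
\[
\omega\asymp\partial_eu\asymp h'\asymp\rho^{1+\alpha}.
\]
We claim that there is $\Lambda$ such that, for $0<|z|<1/\Lambda$,
\begin{equation}\label{holder}
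\osc_{B_\lambda(q)}\partial_eu\le\Lambda\rho\lambda^\alpha\qquad\text{whenever }\Lambda|h'|\le\lambda\le\rho .
\end{equation}
If not, take counterexamples with $\Lambda_j\to\infty$, and choose $\lambda_j$ to maximize the oscillation divided by $\rho\lambda^\alpha$ in this range. Then $\lambda_j/\rho_j\to0$, and the blow-up at $(q(z_j),\lambda_j)$ has a critical point, so it is a cylinder. Lemma \ref{liou} gives an affine function with growth at most $R^\alpha$ and oscillation $1$ on $B_1$. This is impossible, and (\ref{holder}) follows.

Put $r=1/H(X)\asymp\ell+h'$. The function $\partial_eu$ solves $\partial_tw=\Delta w+2\langle\nabla\log H,\nabla w\rangle$, which is uniformly parabolic at scale $r$. By (\ref{holder}) and interior estimates, $|D^j\partial_eu(X)|\le C\rho r^{\alpha-j}$ for $j=1,2$. Since $r\ge c\tau$, $\rho\ge c\sqrt\tau$ and $\rho\le C\sqrt\omega$, we obtain
\begin{equation}\label{de}
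|D\partial_eu|+H^{-1}|D^2\partial_eu|+|D\zeta-e|\le C\eps_1 .
\end{equation}

Write a unit tangent vector as $Y=Y'+\lambda e$ with $Y'\perp e_z$. Since $\langle Y,\nu\rangle=0$ and $|\langle e,\nu\rangle|\asymp\sigma$, we have $|Y'|\ge c\sigma$. Using $D_x^2u\le-c$ and (\ref{de}),
\[
A(Y,Y)=-HD^2u(Y,Y)\ge H(c\sigma^2-C\eps_1).
\]
Finally, $H\sigma\eps_1=(H\sigma^3)^{1/2}\tau^{-\eps}$. Young's inequality gives (\ref{convex}).

\emph{Fast points.} Here $h\le-c\tau$, so $h'\ge c\tau^\theta$ by (\ref{loj}), while $\ell\le C\sqrt\tau$ by (\ref{ell}). Thus $\rho\ge c\tau^{\theta/(1+\alpha)}\gg\ell$. We are in the second case, and $\omega\ge c\tau^\theta$. Differentiate $\omega=\partial_eu+\langle D\zeta-e,Du\rangle$ with $e$ held fixed. Then (A), (Z1), (\ref{de}) and $1/H\le C\sqrt\tau\le C\sqrt\omega$ give (\ref{fine}).
\end{proof}

\section{Proof of Proposition \ref{flat}}

Let $w=v-u$. We first show that $w$ vanishes to infinite order at each point of $\mathcal S$. Fix an irrational $K>0$ and a small $\rho_0$, and take $p_j$ as in (\ref{ekeland}). Since $w=0$ near $p_j$, the maximum
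\[
\Theta_j=\max_{0<\lambda\le\rho_0}\lambda^{-K}\sup_{B_\lambda(p_j)}|w|
\]
is attained at some $\lambda_j$.

Suppose $\Theta_j\to\infty$ along a subsequence. Then $\lambda_j\to0$, and $B_{\lambda_j}(p_j)$ meets $\{u\le0\}$. So $u(p_j)\le|Du(p_j)|\lambda_j+C\lambda_j^2$, and (\ref{ekeland}) gives $Du(p_j)=Dv(p_j)=o(\lambda_j)$. By Lemma \ref{axis}, the blow-ups of both $u$ and $v$ at $(p_j,\lambda_j)$ equal $P$. Lemma \ref{liou} then gives a nonzero finite sum $W$ of homogeneous functions of rational degree with $|W(X)|\le|X|^K$ for all $X$. This is impossible. Hence $\Theta_j$ is bounded, and letting $j\to\infty$ gives $|w|\le C_K|X|^K$.

Next let $X\in M_t$ have distance at least $\tau^\delta/2$ from $\mathcal S$. Then $r=|Du(X)|\ge c\tau^{1/4}$. There is a point of $\mathcal K\cap\{u=0\}$ within distance $2\tau/r\ll r$ of $X$, and $Du=Dv$ there. So both flows are graphs over a common disk of radius $cr$, for times in an interval of length $cr^2$ centered at $0$. The graphs agree at nonnegative times. By (D) and Taylor's theorem, their difference at time $t$ is at most $Cr(Cj\tau/r^2)^j$ for every $j$. Choosing $j$ proportional to $r^2/\tau$ gives $|w(X)|\le Ce^{-cr^2/\tau}$.

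Together these estimates show that $w=O(\tau^K)$ on $M_t$ for every $K$. By (\ref{loj}) and (A), all derivatives of $u$ and $v$ are bounded by powers of $1/\tau$ on balls of radius $c\tau$ about points of $M_t$. By interpolation, all derivatives of $w$ are also $O(\tau^K)$ for every $K$. The implicit function theorem now gives $\phi$, with $|\phi|\le2H|w|$ and with the stated bounds. The bound for $\nabla\phi$ follows by interpolation.

The equation for a normal graph has the form $\partial_t\phi=\Delta\phi+|A|^2\phi+Q$, where
\[
|Q|\le\tau^{-C}(|\phi|+|\nabla\phi|)(|\phi|+|\nabla\phi|+|\nabla^2\phi|).
\]
The last factor is $O(\tau^K)$ for every $K$, and (\ref{lin}) follows.\footnote{A quadratic error is likewise treated as a small linear term, with no loss of derivatives, in \cite{St18}.}\qed

\section{Proof of Proposition \ref{decay}}

For a smooth weight $\Phi$ on the flow, define
\begin{align*}
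\cM&=4\nabla^2\Phi-2HA+\frac\beta\tau g,\\
\cQ&=\partial_t^2\Phi-\frac\beta\tau\partial_t\Phi+4\langle\nabla\Phi,\nabla\partial_t\Phi\rangle-\frac\beta\tau|\nabla\Phi|^2\\
&\qquad+(4\nabla^2\Phi+2HA)(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi+\tfrac12\Delta H^2 .
\end{align*}
Adding $L\log\tau$ to $\Phi$ adds $(\beta-1)L/\tau^2$ to $\cQ$. Adding a multiple of $\tau^{1-\beta}$ changes neither $\cM$ nor $\cQ$. The next lemma is the usual Carleman computation, as in \cite{ESS03}, on a moving hypersurface.

\begin{lemma}\label{carl}
There is a constant $C_0$ with the following property. Let $\chi$ be a smooth cutoff vanishing for $\tau\ge\tau_0$, where $\tau_0$ is small. Suppose that $|\nabla\Phi|\le1/\tau$ on its support, that $e^\Phi\chi\phi=O(\tau^2)$, and that
\begin{equation}\label{pos}
\int_{M_t}\cM(\nabla f,\nabla f)+\cQ f^2\ge C_0\int_{M_t}|\nabla f|^2+(1+H^4)f^2
\end{equation}
for each $t$ and each $f$ supported in the support of $\chi(\cdot,t)$. Then
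\[
\iint\tau^\beta e^{2\Phi}\chi^2\phi^2\le\iint\tau^\beta e^{2\Phi}E_\chi^2,
\]
where $E_\chi=(|\partial_t\chi|+|\Delta\chi|+|\nabla\chi|)|\phi|+2|\nabla\chi||\nabla\phi|$.
\end{lemma}

\begin{proof}
By the decay assumption we may insert a further cutoff near $\tau=0$ and remove it at the end. So let $f=e^\Phi\chi\phi$ have compact support in time. Put
\[
V=\partial_t\Phi+|\nabla\Phi|^2,\quad S=\Delta+V,\quad Z=\partial_t+2\nabla\Phi\cdot\nabla,\quad b=\Delta\Phi-\tfrac12H^2 .
\]
Then $(Z+b-S)f=e^\Phi(\partial_t-\Delta-\frac12H^2)(\chi\phi)$. Along $Z$, the metric changes at the rate $G=4\nabla^2\Phi-2HA$ and the area element at the rate $2b$. So $\mathcal E=\int|\nabla f|^2-Vf^2$ satisfies
\[
\mathcal E'=-2\int(Zf+bf)Sf-\int G(\nabla f,\nabla f)-\int(ZV-\Delta b)f^2 .
\]
Multiply by $\tau^\beta$ and integrate in time. Since $\cQ=ZV-\beta V/\tau-\Delta b$, we get
\[
\iint\tau^\beta\big(\cM(\nabla f,\nabla f)+\cQ f^2\big)=-2\iint\tau^\beta(Zf+bf)Sf\le\iint\tau^\beta|(Z+b-S)f|^2 .
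\]
By (\ref{lin}), $|(Z+b-S)f|\le C(1+H^2)|f|+|\nabla f|+e^\Phi E_\chi$. For large $C_0$, (\ref{pos}) absorbs the first two terms.
\end{proof}

We prove Proposition \ref{decay} first on the side $z>0$. Any other side that is not a finger is treated by reflection. We may assume $\gamma>3/4$. Choose
\[
\gamma<\gamma_1<1,\qquad 0<a<\min(\gamma_1-\gamma,\tfrac1{20}),\qquad 2\eps<\min(1-\gamma_1,1-\theta),
\]
and take $\zeta$ from Proposition \ref{zeta}. From now on $y=\zeta/\sqrt\tau$, and $s=\log(1/\tau)$ as before. We work in $\{y\ge1\}\cap B_{\rho_0}$, where $\rho_0$ is small. There $z>0$, so all points are slow.

\emph{The weight.} Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\psi$ by $\psi=0$ for $y\le2$ and $\psi'=y^a\chi_0(y-1)^{12}$. Then $y\psi''\ge a\psi'$.

Let $s_1$ be large. We choose a smooth nonincreasing function $\Gamma(s)$ with $|\Gamma'|\le\delta^2/2$, and put $k=\exp\int_0^s\Gamma$. The choice is as follows.
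\begin{itemize}
\item For $s\le s_1$, take $\Gamma=\gamma_1$.
\item Then let $\Gamma$ decrease to $3/8$ in a time independent of $s_1$, and keep it there until $k\sqrt\tau\le1$.
\item Then let $\Gamma$ decrease to $\delta$, and keep it there.
\end{itemize}
Set
\[
\mu=k\tau^{(1+a)/2},\qquad\mu_1=\mu(s_1),\qquad\Phi_0=\mu\psi(y),\qquad\Phi=\Phi_0+\mu_1^{1/2}\log\tau .
\]
With $p=\mu\psi'(y)$, we have $k\le\tau^{-\gamma_1}$, $\mu\le C\mu_1$ and $\max(\mu,p)\le k\sqrt\tau$. In particular $|\nabla\Phi|\le1/\tau$. Below, constants and $o(\cdot)$ terms are independent of $s_1$, and the latter refer to $\tau\to0$.

\emph{Positivity.} By (Z3) and $y\psi''\ge a\psi'$,
\[
\nabla^2\Phi\ge-Ck\tau^{-2\eps}g=-o(\tau^{-1})\,g .
\]
Hence $\cM\ge cg/\tau$.

To estimate $\cQ$, write $\partial_s=\tau\partial_t$. By (Z2), $\partial_sy=y/2+e_1$, where $e_1$, $\partial_se_1$ and $\sqrt\tau\,\nabla e_1$ are $o(1)$. Put $p_*=p+\mu^{1/4}p^{3/4}$. The function $\psi_1=y\psi'-(1+a)\psi$ is constant for $y\ge3$, and the choice of $\psi$ gives
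\[
\mu\big(|\psi_1|+y|\psi_1'|+y|\psi''|+|\psi'''|+|\psi''''|\big)\le Cp_* .
\]
Since $\partial_s\Phi_0=\Gamma\Phi_0+\frac12\mu\psi_1+e_1p$, it follows that
\[
\tau^2\Big(\partial_t^2-\frac\beta\tau\partial_t\Big)\Phi_0=\big(\Gamma^2-(\beta-1)\Gamma+\Gamma'\big)\Phi_0+O(p_*)\ge-Cp_* .
\]
Likewise $\tau^2\Delta^2\Phi=O(p_*)$. Using $\psi''\ge0$ and (Z2), we also get
\begin{align*}
4\tau^2\langle\nabla\Phi,\nabla\partial_t\Phi\rangle&\ge(4\Gamma-2a-o(1))\,p^2|\nabla\zeta|^2,\\
\tau^2(4\nabla^2\Phi+2HA)(\nabla\Phi,\nabla\Phi)&\ge-o(p^2).
\end{align*}
Altogether,
\[
\tau^2\cQ\ge(\beta-1)\mu_1^{1/2}+(4\Gamma-2a-\beta-o(1))\,p^2|\nabla\zeta|^2-Cp_*-C .
\]
While $\Gamma\ge3/8$, the second term is at least $p^2/16$, and $Cp_*\le p^2/16+C(1+\mu^{2/5})$. Afterwards $p$ and $\mu$ are at most $1$. Thus $\tau^2\cQ\ge c\mu_1^{1/2}$ for large $s_1$. As $H^2\le n/\tau$, this proves (\ref{pos}) for $\tau\le\tau_0$, with $\tau_0$ independent of $s_1$.

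\emph{The estimate.} Let $\chi$ be the product of $\chi_0(y)$, a spatial cutoff equal to $1$ on $B_{\rho_0/2}$, and a time cutoff equal to $1$ for $\tau\le\tau_0/2$. For fixed $s_1$ we have $\Phi_0\le C_{s_1}\tau^{-\delta}\zeta$. This is bounded where $|X|\le\tau^\delta$, and elsewhere $|\phi|\le Ce^{-c/\sqrt\tau}$. So Lemma \ref{carl} applies.

Its right side is bounded independently of $s_1$. Indeed, $\Phi\le0$ where $y\le2$. The weight is bounded above where $\tau\ge\tau_0/2$. Where the spatial cutoff varies, $\Phi\le\tau^{-\gamma_1}$ and $E_\chi\le Ce^{-c/\tau}$. Therefore
\[
\iint_{\{s_1-1\le s\le s_1,\ y\ge2,\ |X|\le\rho_0/2\}}e^{2\mu\psi}\phi^2\le\exp(Cs_1\mu_1^{1/2}).
\]

Suppose $|\phi|=m_0$ at a point of $B_{\rho_0/4}$ with $s=s_1$ and $y\ge5$. By the derivative bounds, $|\phi|\ge m_0/2$ on a part of this region of measure at least $(m_0\tau)^C$, on which $\mu\psi\ge c\mu_1y$. So $m_0\le\exp(-c\mu_1y)$. Now $\mu_1y=\tau^{-\gamma_1+a/2}\zeta$ and $\gamma_1-a/2>\gamma$. As $s_1$ is arbitrary, this proves the proposition for $z\ge6\sqrt\tau$, with an exponent $\gamma'$ slightly larger than $\gamma$.

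It remains to treat $|z|\le7\sqrt\tau$. After rescaling by $\sqrt\tau$, both hypersurfaces are radial graphs over the part $|z|\le10$ of the tangent cylinder. By (D) they are uniformly analytic. Their difference is at most $\exp(-c\tau^{1/2-\gamma'})$ on $7\le z\le8$. The three-ball inequality for analytic functions, applied a fixed number of times, gives the same bound with a smaller $c$ on $|z|\le9$. This completes the proof.\qed

\section{Proof of Proposition \ref{zero}}

Choose $\theta<\gamma<1$ and $2\eps<1-\gamma$, and now let $k=\tau^{-\gamma}$. At each neck with a finger, take $\zeta$ from Proposition \ref{zeta}. Take also a cutoff $\eta$ with small support, equal to $1$ on a ball $B$ about the neck. Let $\xi$ be the sum of the functions $\eta\zeta$, so that $\xi=0$ if there are no fingers. We use the weight
\[
\Phi=k\xi+L\log\tau+\lambda\tau^{1-\beta},
\]
where $L$ is a large fixed constant and $\lambda>0$ is arbitrary.

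First we claim that
\begin{equation}\label{apriori}
e^{k\xi}|\phi|\le C\exp(-\tau^{-1/4})\quad\text{on }M_t .
\end{equation}
On the part $z\le-7\sqrt\tau$ of a finger this holds because $k\xi\le-k\sqrt\tau$. Elsewhere near $\mathcal S$ it follows from Proposition \ref{decay}, with an exponent larger than $\gamma$. Away from $\mathcal S$ it follows from Proposition \ref{flat}. Since $\beta-1<1/4$, the decay hypothesis of Lemma \ref{carl} holds for every $\lambda$.

We verify (\ref{pos}) for small $\tau$. Neither side depends on $\lambda$, and
\begin{equation}\label{Q}
\begin{split}
\cQ={}&\frac{(\beta-1)L}{\tau^2}+\frac{\gamma(\gamma+1-\beta)k\xi}{\tau^2}+\frac{(4\gamma-\beta)k^2|\nabla\xi|^2}{\tau}\\
&+k^2(4k\nabla^2\xi+2HA)(\nabla\xi,\nabla\xi)+\mathcal N,
\end{split}
\end{equation}
where
\[
|\mathcal N|\le C\big(k\tau^{-1}|\partial_t\xi|+k|\partial_t^2\xi|+k|\Delta^2\xi|+k^2|\langle\nabla\xi,\nabla\partial_t\xi\rangle|+H^4\big).
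\]

\emph{Outside the balls $B$.} Here all points are slow and $\xi\ge0$. Where $\xi$ does not vanish identically, the geometry of $M_t$ is bounded. By (Z1), $k\nabla^2\xi=o(1/\tau)$, so $\cM\ge cg/\tau$. Also
\[
|\mathcal N|\le C\big(k\tau^{-1-\eps}+k^2\tau^{-1/2-\eps}|\nabla\xi|+\tau^{-2}\big)\le k^2|\nabla\xi|^2/\tau+C\tau^{-2}.
\]
Since $4\gamma-\beta>3/2$, we get $\cQ\ge((\beta-1)L-C)\tau^{-2}$. This is at least $C_0(1+H^4)$ for large $L$.

\emph{Inside a ball $B$.} Here $\xi=\zeta$. At fast points $HA=\sigma A/\omega$, and
\[
\kappa:=k\omega\ge c\tau^{\theta-\gamma}\to\infty .
\]
So $4k\pm2/\omega\asymp k$ at these points. Using (\ref{ident}) and (\ref{convex}), and (Z2) at slow points, we find that throughout $B$
\begin{align}
\cM&\ge c\,(kH|\sigma|^3+\tau^{-1})\,g,\label{Mlow}\\
k^2(4k\nabla^2\zeta+2HA)(\nabla\zeta,\nabla\zeta)&\ge ck^3H|\sigma|^3|\nabla\zeta|^2-o(k^2/\tau).\label{cubic}
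\end{align}
By (\ref{short}), the second term of (\ref{Q}) is at least $-Ck\tau^{-1-\theta}=-o(k^2/\tau)$.

At the tip of the finger $\nabla\zeta$ vanishes, so we borrow positivity from $\cM$. Let $J=c_2\eta_1kH\sigma^4$. Here $\eta_1$ is a cutoff supported in $B$ and equal to $1$ near the neck, and $c_2>0$ is small. Expanding $\int J|\nabla f+kf\nabla\zeta|^2\ge0$ gives
\[
\int J|\nabla f|^2\ge\int\big(k\dv(J\nabla\zeta)-k^2J|\nabla\zeta|^2\big)f^2 .
\]
For small $c_2$, (\ref{Mlow}) gives $\cM\ge(J+c/\tau)g$, and $k^2J|\nabla\zeta|^2$ is at most half the positive term in (\ref{cubic}). It therefore suffices to show that
\[
\cQ^*=\cQ+k\dv(J\nabla\zeta)-k^2J|\nabla\zeta|^2\ge C_0(1+H^4).
\]

\emph{Slow points.} By (Z2), $\mathcal N=o(k^2/\tau)$ and
\[
|k\dv(J\nabla\zeta)|\le Ck^2H|\sigma|^3(H+\tau^{-\eps})=o(k^2/\tau).
\]
Since $|\nabla\zeta|\ge1/2$, we get $\cQ^*\ge ck^2/\tau\gg\tau^{-2}$, as required.

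\emph{Fast points.} Here $\sigma>0$, $k\sigma=\kappa H$ and $c\tau^{-1/2}\le H\le k$, and $\eta_1=1$ nearby. Put
\[
\mathcal R=\kappa^3H^4|\nabla\zeta|^2+\kappa^2H^4+k^2/\tau .
\]
Two applications of the arithmetic-geometric mean inequality give
\begin{equation}\label{small}
\kappa^2H^4|\nabla\zeta|\le\kappa^{-1/2}\mathcal R=o(\mathcal R),\qquad
k^2H^2\eps_1\le\tau^{-\eps}(\tau/\omega)^{1/2}\,\mathcal R=o(\mathcal R).
\end{equation}

Since $DH=H^2D^2u\,\nu$, (\ref{ident}) and (\ref{fine}) give
\[
|\langle\nabla\zeta,\nabla H\rangle|\le CH^2\min(\eps_1+\sigma,|\nabla\zeta|)\le CH^2(\eps_1+\sigma|\nabla\zeta|).
\]
The last step uses $\max(\sigma,|\nabla\zeta|)\ge1/2$.

Let $F$ be either $\partial_t\zeta$ or $\Delta\zeta$. By (\ref{ident}) and (Z1), $F-H^2\omega$ is $O(\tau^{-\eps})$. Each further spatial derivative of this remainder costs a factor $H$, and each time derivative a factor $H^2$. Moreover $\tau^{-\eps}\le CH\eps_1$. So (\ref{fine}) gives
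\begin{gather*}
|F|\le CH(\sigma+\eps_1),\qquad|\partial_tF|+|\Delta F|\le CH^3(\sigma+\eps_1),\\
|\langle\nabla\zeta,\nabla F\rangle|\le CH^2(\sigma^2|\nabla\zeta|+\eps_1).
\end{gather*}
With (\ref{small}), it follows that
\[
|\mathcal N|\le C\big(\kappa H^4+\kappa^2H^4|\nabla\zeta|+k^2H^2\eps_1\big)=o(\mathcal R).
\]

Next, $\Delta\zeta=H\sigma+O(\tau^{-\eps})$ and $|\nabla(H\sigma^4)|\le CH^2\sigma^3$. Hence
\[
k\dv(J\nabla\zeta)=c_2\kappa^2H^4\sigma^3+o(\mathcal R).
\]
Combining this with (\ref{Q}) and (\ref{cubic}),
\[
\cQ^*\ge c\big((\kappa^3H^4+k^2/\tau)|\nabla\zeta|^2+\kappa^2H^4\sigma^3\big)-o(\mathcal R).
\]
The first term is at least $c\mathcal R$. This is clear if $|\nabla\zeta|\ge1/2$. Otherwise $\sigma\ge1/2$, and then $\kappa^2H^4=k^2H^2\sigma^2\ge ck^2/\tau$. Thus $\cQ^*\ge c\kappa^2H^4\gg1+H^4$. This completes the proof of (\ref{pos}).

Finally, apply Lemma \ref{carl} with a cutoff that depends only on time and equals $1$ for $\tau\le\tau_0/2$. It gives
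\[
\iint_{\{\tau\le\tau_0/4\}}\tau^{\beta+2L}e^{2k\xi}\phi^2\le C\exp\Big(2\lambda\big[(\tau_0/2)^{1-\beta}-(\tau_0/4)^{1-\beta}\big]\Big),
\]
with $C$ and $\tau_0$ independent of $\lambda$. The right side tends to zero as $\lambda\to\infty$. Hence $\phi=0$ for $\tau\le\tau_0/4$.\qed

\end{document}
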